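\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Groups with positive first $\ell^2$-Betti number split measurably}
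\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a measured analogue of Stallings' theorem on ends of groups.
If $\Gamma$ is a countable group and $0<c<\beta_1^{(2)}(\Gamma)$, then the
orbit relation of some free ergodic action of $\Gamma$ is the free product
of an ergodic relation and a treeable relation of cost $c$. This solves a
problem of Alvarez and Gaboriau: a nonamenable group is measurably freely
indecomposable exactly when its first $\ell^2$-Betti number vanishes. As an
application, $\beta_1^{(2)}(\Gamma)>0$ implies
$H^2_b(\Gamma,\ell^2\Gamma)\neq0$. We also show that every infinite finitely
generated group with the Haagerup property has cost
$1+\beta_1^{(2)}(\Gamma)$.
\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper $\Gamma$ is a countably infinite group and
$\beta_1(\Gamma)\in[0,\infty]$ is its first $\ell^2$-Betti number. Actions
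and equivalence relations preserve a standard probability measure (they are
p.m.p.), and null sets are ignored.

Dai \cite{Dai} recently proved that ergodic treeable relations are richly
ergodic in the sense of Kechris \cite{Kechris}, that is, their generic
subrelation is ergodic. The proof begins by writing a non-hyperfinite
treeable relation as a free product $F*R$, with $F$ ergodic and $R$ treeable
of positive cost. We determine which groups have a free action whose orbit
relation decomposes in this way.

The algebraic model is Stallings' theorem \cite{Stallings}: a finitely
generated group splits over a finite subgroup if and only if
$H^1(\Gamma,\Z\Gamma)\neq0$. Measured free products are more flexible. For
example, surface groups have one end, but they have treeable actions.
Alvarez and Gaboriau \cite{AG} call a group \emph{measurably freely
indecomposable} if none of its free actions has an orbit relation with an
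essential free product decomposition. They prove that nonamenable groups
with $\beta_1(\Gamma)=0$ have this property \cite[Theorem~1.2]{AG}, and they
raise the problem of the converse. Tucker-Drob and Wr\'obel \cite{TDW}
single it out as an important open problem. Essential splittings were known
for groups measure equivalent to free products, among them the treeable
groups of \cite{CGMTD}. Our first theorem obtains them from the Betti number
alone.

\begin{theorem}\label{thm:split}
Let $\Gamma$ be a countable group and let $0<c<\beta_1(\Gamma)$. There is a
free ergodic p.m.p. action of $\Gamma$ whose orbit relation is a free product
\[
 E=F*R,
\]
where $F$ is ergodic and $R$ is treeable of cost $c$.
\end{theorem}

No finite generation, finite presentation or approximation property is
assumed.

\begin{corollary}\label{cor:mfi}
A nonamenable countable group $\Gamma$ is measurably freely indecomposable
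if and only if $\beta_1(\Gamma)=0$.
\end{corollary}

The theorem makes arguments with trees available for every group with
$\beta_1(\Gamma)>0$. We give three instances.

\begin{corollary}\label{cor:applications}
Suppose that $\beta_1(\Gamma)>0$. Then
\begin{enumerate}
\item $H^2_b(\Gamma,\ell^2\Gamma)\neq0$;
\item the wreath products $A\wr\Gamma$, for $A$ a nontrivial countable
amenable group, are all orbit equivalent; and
\item $\Gamma$ has a free ergodic action whose orbit relation has a strongly
increasing exhaustion, and hence is richly ergodic.
\end{enumerate}
\end{corollary}

Part~(i) places $\Gamma$ in the class $\mathcal C_{\mathrm{reg}}$ of Monod and
Shalom \cite{MS}. Thom \cite{Thom} had studied the two conditions
$\beta_1(\Gamma)>0$ and $\Gamma\in\mathcal C_{\mathrm{reg}}$ side by side; the
first is now seen to imply the second. Part~(ii) combines
Theorem~\ref{thm:split} with \cite{TDW}, and part~(iii) combines it with
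\cite{Dai}.

Our second theorem concerns the cost of a group, the infimum of the costs of
its free actions. Gaboriau proved that it is at least $1+\beta_1(\Gamma)$
\cite[Corollaire~3.23]{Gab02} and asked whether equality always holds. The
answer is known to be positive for treeable groups and direct products
\cite{Gab00}, for Kazhdan groups \cite{HP}, and for one-relator groups
\cite{PW}, among others. The choice of action matters, since fixed price can
fail \cite{OAI}.

\begin{theorem}\label{thm:cost}
Every infinite finitely generated group $\Gamma$ with the Haagerup property
has a free mixing p.m.p. action of cost $1+\beta_1(\Gamma)$.
\end{theorem}

This answers Gaboriau's question for all finitely generated groups acting
metrically properly on CAT(0) cube complexes. It also shows that every
lattice in $\mathrm{SO}(n,1)$, $n\geq3$, or in $\mathrm{SU}(n,1)$, $n\geq2$,
has cost one. We do not settle the question for arbitrary groups.

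Both proofs use a Gaussian field $f$ on $\Gamma$ whose covariance $\varphi$
is close to $1$ on a large finite set. Such a field varies slowly, so a
dimension count produces $\ell^2$-cocycles supported where $f$ is high.
Moreover, adding a multiple of $\varphi$ to $f$ raises the field near the
identity and has little effect where $\varphi$ is small. Under the Haagerup
property, $\varphi$ can be taken to be small outside a finite set, and this
gives Theorem~\ref{thm:cost} quickly.

For a general group the level sets of $\varphi$ are infinite. The main step
towards Theorem~\ref{thm:split} is to choose $\varphi$ so that, on each level
set, the values of most $\ell^2$-cocycles have countable closure. We build
$\varphi$ from a Poisson version of the iteration that Hutchcroft and Pete
\cite{HP} introduced for Kazhdan groups; see \cite{MR} for a related link
between percolation and the Haagerup property. Gaps in the set of values
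then give cuts of $\Gamma$. We turn the cuts into a tree by lexicographic
minimization, an idea taken from Bergman's work on Stallings' theorem
\cite{Bergman}; see also \cite{DD}.

Section~2 fixes notation, and Section~3 proves three estimates on von Neumann
dimension. Section~4 constructs the function $\varphi$.
Theorem~\ref{thm:split} is proved in Section~5 and its corollaries in
Section~6. Section~7 proves Theorem~\ref{thm:cost} and depends only on
Section~2.

\section{Preliminaries}

\subsection{Invariant random graphs and free products}

An \emph{edge} is an ordered pair $e=(x,y)$ of distinct elements of $\Gamma$.
Its \emph{origin} is $o(e)=x$ and its \emph{label} is $x^{-1}y$. We write
$\cE$ for the set of all edges and $e_s=(1,s)$. Paths may traverse edges in
either direction. For $A\subseteq\Gamma$, let $\partial A$ be the set of all
edges in $\cE$ with exactly one endpoint in $A$. The letter $S$, with or
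without decorations, denotes a finite symmetric subset of
$\Gamma\setminus\{1\}$, and $\cE_S$ is the set of edges with label in $S$.

The group acts on all of these by left translation. An \emph{invariant
random} object is an equivariant measurable map defined on a p.m.p.
$\Gamma$-space $X$. Adding independent objects amounts to passing to a product
action. The \emph{density} of an invariant random set $C\subseteq\cE$ is
\[
 \den C=\sum_{s\neq1}\PP(e_s\in C).
\]

Suppose that the action on $X$ is free, with orbit relation $E$, and identify
$\Gamma$ with the orbit of $x$ by $g\mapsto g^{-1}x$. Then $C$ becomes a Borel
graph of cost at most $\den C$, with equality if $C$ never contains both
orientations of an edge. Let $E_C$ be the relation it generates. An invariant
random equivalence relation $F$ on $\Gamma$ becomes a subrelation of $E$. If
contracting the $F$-classes turns $(\Gamma,T)$ into a tree, then
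$E=F*E_T$, and $E_T$ is treeable of cost $\den T$ by
\cite[Th\'eor\`eme~IV.1]{Gab00}.

\subsection{Dimension}

We use real Hilbert spaces; the complex theory applies after
complexification. Subspaces and spans are closed. The essentially bounded
invariant random operators on $\ell^2(\cE_S)$ form a finite von Neumann
algebra with trace
\[
 \tr A=\sum_{s\in S}\EE\langle A\delta_{e_s},\delta_{e_s}\rangle .
\]
An invariant random subspace $L$ has dimension $\dim L=\tr P_L$, where $P_L$
is the orthogonal projection. The same definitions apply to $\ell^2\Gamma$. We
use the following standard facts; see \cite{Luck}.
\begin{enumerate}
\renewcommand{\labelenumi}{(D\arabic{enumi})}
\item Dimension is faithful and continuous along monotone sequences.
\item For a bounded invariant random operator $A$, we have
$\dim L=\dim(L\cap\ker A)+\dim\overline{AL}$.
\item The codimension of one subspace in another does not increase when both
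are intersected with a third, or replaced by their closed images under $A$.
\item If $A\colon L\to L'$ has dense range and $N\subseteq L'$ is an
invariant random subspace, then $A(A^{-1}N)$ is dense in $N$.
\item We have $\dim\ell^2(C)=\den C$. Hence $\dim L\geq\den C$ whenever $L$
contains an equivariant family of nonzero, pairwise orthogonal vectors indexed
by $C$.
\end{enumerate}
Facts (D3) and (D4) follow from (D1) and (D2) by counting dimensions.

\subsection{Cocycles}

For $h\colon\Gamma\to\R$, put $dh(x,y)=h(y)-h(x)$. A \emph{cycle} is a vector
$\sum_{i<n}\delta_{(x_i,x_{i+1})}$ with $x_n=x_0$. Let
$Z_S\subseteq\ell^2(\cE_S)$ be the orthogonal complement of the cycles
supported in $\cE_S$. It consists of the square-summable functions of the form
$dh|_{\cE_S}$. We abbreviate restriction to $\cE_S$ by $|_S$, and define
\[
 H_S=\bigcap_{S'\supseteq S}\overline{Z_{S'}|_S}\subseteq Z_S.
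\]
If $S$ generates $\Gamma$, then $H_S=Z_S$ has dimension $1+\beta_1(\Gamma)$.
The next lemma is the substitute for general countable groups.

\begin{lemma}\label{lem:stable}
For $S\subseteq S'$, restriction maps $H_{S'}$ onto a dense subset of $H_S$.
Moreover, $\sup_S\dim H_S\geq1+\beta_1(\Gamma)$.
\end{lemma}

\begin{proof}
As $S''$ grows, the codimension of $H_{S'}$ in $\overline{Z_{S''}|_{S'}}$ tends
to zero. By (D3), so does the codimension of $\overline{H_{S'}|_S}$ in
$\overline{Z_{S''}|_S}$. The space $H_S$ lies between these two, which proves
the first assertion.

The cocycle module $Z^1(\Gamma,\ell^2\Gamma)$ consists of the functions $dh$
that are square-summable on every $\cE_S$. Its dimension over the group von
Neumann algebra $L\Gamma$, in L\"uck's sense, is $1+\beta_1(\Gamma)$
\cite[Section~2]{PT}. This is the supremum of the dimensions of its finitely
generated submodules $M$. Write $M$ as a quotient of $(L\Gamma)^m$. The
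kernels of the maps $(L\Gamma)^m\to M|_S$ are weakly closed and decrease to
the kernel of $(L\Gamma)^m\to M$. Thus $\dim M=\sup_S\dim M|_S$, and
$M|_S\subseteq H_S$.
\end{proof}

For $e\in\cE_S$ let $v_e=P_{H_S}\delta_e$, and for $C\subseteq\cE_S$ let
$\Span C$ be the span of $\{v_e:e\in C\}$. Then $\dim\Span C\leq\den C$. For
$g\in\langle S\rangle$, let $b_S(g)$ be the sum of the vectors
$v_{(x_i,x_{i+1})}$ along a path in $\cE_S$ from $1$ to $g$. It does not
depend on the path, $b_S$ is a cocycle on $\langle S\rangle$, and
\[
 \langle\xi,b_S(g)\rangle=h(g)-h(1)\qquad\text{for }\xi=dh|_S\in H_S .
\]

\subsection{Gaussian fields}

A real positive definite function $\varphi$ with $\varphi(1)=1$ determines an
invariant centered Gaussian field $f\colon\Gamma\to\R$ with
$\EE f(x)f(y)=\varphi(x^{-1}y)$. Computing covariances shows that
\begin{equation}\label{eq:gauss}
 f-f(1)\varphi\quad\text{is independent of}\quad f(1).
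\end{equation}

\section{Three dimension estimates}

The first estimate bounds the span of the deterministic vectors that are
likely to lie in a random subspace.

\begin{lemma}\label{lem:closure}
Let $L\subseteq\ell^2(\cE_S)$ be an invariant random subspace. Let $V$ be the
span of all $v\in\ell^2(\cE_S)$ with $\PP(v\in L)\geq1/2$. Then $V$ is
$\Gamma$-invariant and $\dim V\leq2\dim L$.
\end{lemma}

\begin{proof}
Invariance is clear. We first show that for $w\in\ell^2(\cE_S)$ and an
invariant random set $A\subseteq\Gamma$,
\begin{equation}\label{eq:sample}
 \dim\Span\{gw:g\in A\}\geq\PP(1\in A)\,\dim\Span(\Gamma w).
\end{equation}
The operator $\delta_g\mapsto gw$ is closable, because its adjoint is defined
on finitely supported vectors. Let $UD$ be the polar decomposition of its
closure, and let $P_n$ be the spectral projection of $D$ for $[1/n,\infty)$.
The bounded equivariant operator $D^{-1}P_nU^*$ sends $gw$ to $P_n\delta_g$.
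Hence the left side of \eqref{eq:sample} is at least
\[
 \dim\overline{P_n\ell^2(A)}\geq\tr(1_AP_n1_A)=\PP(1\in A)\tr P_n .
\]
Since $\tr P_n\to\dim\Span(\Gamma w)$, this proves \eqref{eq:sample}.

Choose a dense sequence $(u_i)_{i\geq1}$ among the vectors defining $V$. Let
$V_j$ be the span of all translates $gu_i$ with $i\leq j$, and let $L_j$ be the
span of those translates that belong to $L$. Let $w_j$ be the projection of
$u_j$ to $V_j\ominus V_{j-1}$. The projection onto $V_j\ominus V_{j-1}$ kills
$L_{j-1}$, and the image of $L_j$ contains $gw_j$ whenever $gu_j\in L$. By
\eqref{eq:sample},
\[
 \dim L_j-\dim L_{j-1}\geq\tfrac12(\dim V_j-\dim V_{j-1}).
\]
Summing over $j$ finishes the proof.
\end{proof}

The second estimate provides many edges, none of which is spanned by the
others. For an invariant random edge set $B$, take fresh i.i.d. uniform
variables $u(e)\in[0,1]$ and put $B_t=\{e\in B:u(e)<t\}$.

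\begin{lemma}\label{lem:basis}
Let $C_0\subseteq\cE_S$ be an invariant random set. There is an invariant
random set $B\subseteq\cE_S\setminus C_0$ with
$\den B\geq\dim H_S-\den C_0$ such that, for each $t<1$, almost surely
\[
 v_e\notin\Span\bigl(C_0\cup(B_t\setminus\{e\})\bigr)
 \qquad\text{for all }e\in B.
\]
\end{lemma}

\begin{proof}
For any invariant random $B\subseteq\cE_S$, the function
$r(t)=\dim\Span(C_0\cup B_t)$ is Lipschitz. We claim that its right derivative
at each $t<1$ is
\begin{equation}\label{eq:derivative}
 D(t)=\den\bigl\{e\in B:v_e\notin\Span(C_0\cup(B_t\setminus\{e\}))\bigr\}.
\end{equation}
Let $Q$ be the projection onto $H_S\ominus\Span(C_0\cup B_t)$, and put
$B'=\{e\in B\setminus B_t:Q\delta_e\neq0\}$. The condition on $e$ in
\eqref{eq:derivative} does not involve $u(e)$, so $\den B'=(1-t)D(t)$. Given
$C_0$, $B$ and $B_t$, the edges of $B'$ belong to $B_{t+\delta}$ independently
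with probability $\delta'=\delta/(1-t)$. Hence
$r(t+\delta)-r(t)\leq\delta D(t)$.

For the lower bound, fix $\kappa>0$ and let
$B^\kappa=\{e\in B':\|Q\delta_e\|\geq\kappa\}$. Let $G$ be the Gram operator of
the unit vectors $Q\delta_e/\|Q\delta_e\|$, for
$e\in B^\kappa\cap B_{t+\delta}$. Then
\[
 \tr G=\delta'\den B^\kappa,\qquad
 \tr G^2\leq\tr G+(\delta')^2\kappa^{-4}|S|.
\]
The increment $r(t+\delta)-r(t)$ is at least the rank of $G$, which is at
least $(\tr G)^2/\tr G^2$ when $G\neq0$. Letting $\delta\to0$ and then
$\kappa\to0$ proves the claim.

Apply the claim first to the set of all edges $\cE_S$, and define
\[
 B=\bigl\{e\in\cE_S:v_e\notin\Span(C_0\cup\{e':u(e')<u(e)\})\bigr\}.
\]
Then $\den B=\int_0^1D(t)\,dt=\dim H_S-\dim\Span C_0$. Now form $B_t$ using
new uniform variables. For $e\in B_t$, project $v_e$ orthogonally to the span
of $C_0$ and the edges of $B_t$ that precede $e$ in the first ordering. The
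resulting vectors are nonzero and pairwise orthogonal. By (D5),
\[
 \dim\Span(C_0\cup B_t)=\dim\Span C_0+t\den B .
\]
The claim, applied to $B$, now gives $D(t)=\den B$, as required.
\end{proof}

The third estimate says that cocycles can be confined to almost invariant
sets. We call a sequence of invariant random sets $A_j\subseteq\Gamma$
\emph{almost invariant} if $\PP(1\in A_j,\ g\notin A_j)\to0$ for every $g$.

\begin{lemma}\label{lem:local}
Let $C\subseteq\cE_S$ be an invariant random set and let $(A_j)$ be almost
invariant. Let $Z$ consist of the elements of $H_S$ vanishing on $C$, and let
$Z^j\subseteq Z$ consist of those supported on edges with origin in $A_j$.
Suppose that $L_j\subseteq Z^j$ are invariant random subspaces whose
codimension in $Z^j$ tends to zero. Then, for every $e\in\cE_S$,
\[
 \EE\bigl[1_{\{1\in A_j\}}\|(P_Z-P_{L_j})\delta_e\|^2\bigr]\longrightarrow0 .
\]
\end{lemma}

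\begin{proof}
Let $\pi_j$ be the coordinate projection onto the edges with origin in $A_j$,
and fix $\varepsilon>0$. Choose $S'\supseteq S$ such that $H_S$ has codimension
at most $\varepsilon$ in $\overline{Z_{S'}|_S}$. Choose finitely many cycles in
$\cE_{S'}$ whose translates span a subspace of codimension at most
$\varepsilon$ in $Z_{S'}^\perp$. Keep the translates whose vertices all lie in
$A_j$ or all lie outside $A_j$, and let $M_j$ be their orthogonal complement in
$\ell^2(\cE_{S'})$.

The space $M_j$ is $\pi_j$-invariant. The probability that a given translate
is discarded tends to zero, so for large $j$ the space $Z_{S'}$ has
codimension at most $2\varepsilon$ in $M_j$. Therefore
\[
 N_j=\overline{M_j|_S}\cap\ell^2(\cE_S\setminus C)
\]
is $\pi_j$-invariant and contains $Z$ with codimension at most
$3\varepsilon$. By (D3), $Z^j=Z\cap\pi_jN_j$ has codimension at most
$3\varepsilon$ in $\pi_jN_j$. It follows that
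\[
 \tr\bigl(\pi_j(P_Z-P_{L_j})\bigr)\leq\dim\pi_jN_j-\dim L_j
 \leq3\varepsilon+o(1).
\]
The left side is the sum of the expectations in the statement over the edges
$e_s$, $s\in S$. The case of a general edge follows by translation and almost
invariance.
\end{proof}

\section{Cocycles on level sets of positive definite functions}

The following proposition is immediate for groups with the Haagerup property,
where the level sets can be made finite. It holds for every group.

\begin{proposition}\label{prop:countable}
Let $S$ and $\varepsilon>0$ be given. There are a positive definite function
$\varphi\colon\Gamma\to[0,1]$ supported on $\langle S\rangle$, with
$\varphi(1)=1$ and $\varphi>1-\varepsilon$ on $S$, and a $\Gamma$-invariant
subspace $V\subseteq H_S$ with $\dim V<\varepsilon$, such that for every
$\delta>0$ the set $W=\{\varphi\geq\delta\}$ has the following properties.
\begin{enumerate}
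\item The set $b_S(W)$ is bounded.
\item For every $\xi\in H_S\ominus V$, the set
$\{\langle\xi,b_S(g)\rangle:g\in W\}$ has countable closure in $\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $b=b_S$. Connectedness refers to the graph $\cE_S$, and the
\emph{clusters} of a set $\omega\subseteq\Gamma$ are its connected components.
Two sets \emph{touch} if they meet or are joined by an edge of $\cE_S$. For
$K\subseteq\Gamma$, let $\cE(K)$ be the set of edges of $\cE_S$ with origin in
$K$.

Fix an integer $k\geq1$ with $(2/3)^k<\varepsilon$, and put
$\theta=\varepsilon/(5|S|)$. Choose a multiple $N$ of $k$ so large that
\begin{equation}\label{eq:N}
 \theta\,\frac{\log(N/2)}{2k}\geq1,
\end{equation}
and put $p=k/N$ and $q=1-e^{-p}\leq p$.

We define invariant $\sigma$-finite measures $\nu_n$ on the nonempty connected
subsets of $\Gamma$, each satisfying $\nu_n\{K:1\in K\}=1$. Let $\nu_0$ be
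counting measure on singletons. Given $\nu_n$, let $\omega_n$ be the union of
the sets of a Poisson process with intensity $p\nu_n$, and put
\[
 \nu_{n+1}(\cK)=\frac1q\,\EE\,\#\{\text{clusters of $\omega_n$ that belong to
 $\cK$}\}.
\]
For $s\in S$, the numbers $\gamma_n=\nu_n\{K:1\in K,\ s\notin K\}$ satisfy
\[
 \gamma_{n+1}=\frac{\PP(1\in\omega_n,\ s\notin\omega_n)}q
 =\frac{e^{-p}(1-e^{-p\gamma_n})}q
 \leq\frac{p}{e^p-1}\,\gamma_n\leq\frac{\gamma_n}{1+p/2}.
\]
Hence $\gamma_N\leq(2/3)^k<\varepsilon$. The function
$\tau(g)=\nu_N\{K:1,g\in K\}$ is positive definite and supported on
$\langle S\rangle$, and it exceeds $1-\varepsilon$ on $S$. Put
\[
 \varphi(g)=\tau(g)\exp(-\lambda\|b(g)\|^2)
\]
on $\langle S\rangle$, and $\varphi=0$ elsewhere. This function is positive
definite by Schoenberg's theorem. For small $\lambda>0$ it exceeds
$1-\varepsilon$ on $S$, and it clearly satisfies (i).

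To define $V$, let $\bar\nu=\frac1{2N}\sum_{n=1}^{2N}\nu_n$. Let
$(\Pi_t)_{t>0}$ be Poisson processes with intensities $t\bar\nu$, increasing in
$t$ and with independent increments. Put
\[
 L=\Span\bigcup_{K\in\Pi_{2\theta}}\cE(K),
\]
and let $V\subseteq H_S$ be the space associated with $L$ in
Lemma~\ref{lem:closure}. Then $\dim V\leq4\theta|S|<\varepsilon$. It remains to
prove (ii).

Fix finite sets $\Phi_r\uparrow\Gamma$. For an infinite set $Y\subseteq\Gamma$,
let $R_r$ be the set of points joined to $Y\setminus\Phi_r$ by a possibly empty
path in
\[
 \bigcup\{\cE(K):K\in\Pi_{1/r},\ K\cap\Phi_r=\varnothing\}.
\]
The random sets $R_r$ decrease with $r$. For a fixed $K\subseteq\Gamma$, the
event that $K$ meets every $R_r$ is a tail event for the independent layers
$\Pi_{1/r}\setminus\Pi_{1/(r+1)}$, so it has probability zero or one. In the
second case we say that $K$ is \emph{attached} to $Y$. Let $\cK(Y)$ be the
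Borel family of sets attached to $Y$. It is closed under taking supersets, it
contains every set that meets $Y$ infinitely often, and it contains no finite
set.

\begin{claim}\label{clm:onset}
If $Y$ is infinite and $\inf_Y\tau>0$, then $\nu_m(\cK(Y))\geq1/p$ for some
$m$ with $1\leq m\leq N$.
\end{claim}

\begin{proof}[Proof of the claim]
The restriction of $\nu_N$ to $\{K:1\in K\}$ is a probability measure. By
Fatou's lemma, it gives positive mass to the sets meeting $Y$ infinitely often.
So there is a least $m\leq N$ with $\nu_m(\cK(Y))>0$, and $m\geq1$. Let
$\omega=\omega_{m-1}$, taken independent of $(\Pi_t)$.

Fix a connected set $K_0$ that is not attached to $Y$. We show that, almost
surely, if $\omega\cup K_0$ has an attached cluster then so does $\omega$.
Suppose that this fails with positive probability, and consider an $\omega$
for which it fails. The attached cluster of $\omega\cup K_0$ is the union of
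$K_0$ and the clusters of $\omega$ touching $K_0$. Almost surely this union
meets every $R_r$, while each of its countably many pieces meets only finitely
many $R_r$. Thus every $R_r$ meets infinitely many clusters of $\omega$ that
touch $K_0$. Integrating over $\omega$, we find that, with positive
probability,
\[
 \nu_m\{K:K\text{ touches }K_0\text{ and meets }R_{r+1}\}=\infty
 \qquad\text{for all }r.
\]
The sets meeting $\Phi_r$ have finite $\nu_m$-measure. The layer
$\Pi_{1/r}\setminus\Pi_{1/(r+1)}$ is independent of $R_{r+1}$, and its
intensity is at least a positive multiple of $\nu_m$. On the event above, this
layer therefore almost surely contains a set $K$ that avoids $\Phi_r$, touches
$K_0$, and meets $R_{r+1}\subseteq R_r$. Then $K\cup KS\subseteq R_r$, so $K_0$
meets $R_r$. This holds for all $r$ with positive probability, contrary to the
choice of $K_0$.

By minimality of $m$, the above applies to $\nu_{m-1}$-almost every $K_0$. So
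the indicator of the event that $\omega$ has an attached cluster is almost
surely unchanged when a point is added to the Poisson process defining
$\omega$. By the Poincar\'e inequality for Poisson processes
\cite[Theorem~18.7]{LastPenrose}, the variance of a functional is at most the
mean square of this change, integrated against the intensity. The indicator is
thus constant. Since $\nu_m(\cK(Y))>0$, it equals one, and
$\nu_m(\cK(Y))\geq1/q\geq1/p$.
\end{proof}

\begin{claim}\label{clm:persist}
Let $\cK$ be a Borel family closed under taking supersets. If
$\nu_m(\cK)\geq1/(2p)$ for some $1\leq m\leq N$, then
$\theta\bar\nu(\cK)\geq1$.
\end{claim}

\begin{proof}[Proof of the claim]
Put $I_n=p\nu_n(\cK)$. If the Poisson process defining $\omega_n$ contains a
member of $\cK$, then $\omega_n$ has a cluster in $\cK$. Hence
$I_{n+1}\geq1-e^{-I_n}$. Since $1-e^{-x}\geq x/(1+x)$, induction gives
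$I_{m+j}\geq1/(j+2)$. Thus
\[
 \bar\nu(\cK)\geq\frac1{2Np}\sum_{j=0}^N\frac1{j+2}\geq\frac{\log(N/2)}{2k},
\]
and we apply \eqref{eq:N}.
\end{proof}

Now fix $W=\{\varphi\geq\delta\}$, and let $\Sigma$ be the weak closure of
$b(W)$. It is weakly compact and metrizable. For each
$a\in\Sigma\setminus b(W)$, choose distinct $y_i\in W$ with $b(y_i)\to a$
weakly, and put $Y_a=\{y_1,y_2,\ldots\}$. Fix a countable family $\mathfrak A$
that is dense among the Borel sets of finite $\bar\nu$-measure. By
Claim~\ref{clm:onset}, we can assign to $a$ an index $m\in[1,N]$ and a set
$\mathcal A\in\mathfrak A$ with
\[
 \nu_m(\mathcal A)>\frac3{4p},\qquad
 \nu_m\bigl(\mathcal A\setminus\cK(Y_a)\bigr)<\frac1{8p}.
\]

Suppose that $a$ and $a'$ are assigned the same pair $(m,\mathcal A)$. Then
Claim~\ref{clm:persist} applies to $\cK(Y_a)\cap\cK(Y_{a'})$. With probability
at least $1-e^{-1}$, the process $\Pi_{2\theta}\setminus\Pi_\theta$ therefore
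contains a set $K$ attached to both $Y_a$ and $Y_{a'}$. This process is
independent of $(\Pi_t)_{t\leq\theta}$. So almost surely on this event, for
$x\in K$ and all large $r$, there is a point $y\in Y_a\setminus\Phi_r$ joined
to $x$ by edges used in the definition of $L$. For such a point,
$b(y)-b(x)\in L$. As $L$ is weakly closed, $a-b(x)\in L$. Likewise
$a'-b(x)\in L$. Hence $\PP(a-a'\in L)\geq1/2$, and $a-a'\in V$.

There are only countably many pairs $(m,\mathcal A)$, so $\Sigma$ is countable
modulo $V$. For $\xi\perp V$, the compact set
$\{\langle\xi,a\rangle:a\in\Sigma\}$ is thus countable. This proves (ii).
\end{proof}

\section{Groups with positive first $\ell^2$-Betti number split measurably}

We first convert cocycles into cuts, and then cuts into a tree. In a
one-ended group the cuts we need have infinite boundary in the Cayley graph.
The following weaker finiteness condition suffices.

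\begin{definition}
A \emph{level function} is an invariant random map
$\ell\colon\cE\to\{0,1,2,\ldots\}$. A set $A\subseteq\Gamma$ is \emph{thin} if
$\partial A$ contains only finitely many edges of each level.
\end{definition}

\subsection{Thin sets from cocycles}

\begin{proposition}\label{prop:thin}
Let $C\subseteq\cE_S$ be an invariant random set and let $\varepsilon>0$. There
is a level function $\ell\geq1$, independent of $C$, with the following
property. Outside a set of edges of density at most $\varepsilon$, every
$e\in\cE_S$ with $v_e\notin\Span C$ lies in the boundary of a thin set $A$
such that $\partial A\cap C=\varnothing$.
\end{proposition}

\begin{proof}
We will choose sets $S=S_1\subseteq S_2\subseteq\cdots$ exhausting
$\Gamma\setminus\{1\}$, and positive definite functions $\varphi_k$ supported on
$\langle S_{k+1}\rangle$. Let $f_k$ be Gaussian fields with covariances
$\varphi_k$, independent of each other and of $C$. The level function will be
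\[
 \ell(e)=\min\{k\geq1:e\in\cE_{S_k}\text{ and }f_k(o(e))\leq0\},
\]
which is almost surely finite. By invariance, it suffices to treat the edges
$e_s$, $s\in S$, with failure probability at most $\varepsilon/|S|$ for each.

We use auxiliary fields that are raised at the identity. Let $a_k$ be further
independent variables, each a standard Gaussian conditioned to exceed $1$, and
put
\[
 \tilde f_k=f_k+(a_k-f_k(1))\varphi_k,\qquad
 W_k=\Bigl\{g:\varphi_k(g)\geq\frac1{1+|a_k-f_k(1)|}\Bigr\}.
\]
By \eqref{eq:gauss}, $\tilde f_k$ has the law of $f_k$ conditioned on
$f_k(1)>1$. Also,
\begin{equation}\label{eq:bump}
 f_k(x)\leq0\ \text{ and }\ \tilde f_k(x)>1\quad\Longrightarrow\quad x\in W_k .
\end{equation}
Define $\tilde C_1=C$ and
\[
 \tilde C_{k+1}=\tilde C_k\cup\{e\in\cE_{S_k}:\tilde f_k(o(e))\leq1\}.
\]
Let $C_k$ be the invariant random sets defined in the same way from the fields
$f_k$.

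Fix $s\in S$ and work on the event $v_{e_s}\notin\Span C$. We construct
measurable random vectors $\xi_k\in H_{S_k}$, closed balls
$\cU_k\subseteq H_{S_k}$ with center $\xi_k$ and radius
$\rho_k\in(0,2^{-k})$, and nondegenerate compact intervals $J_k$, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\xi_k$ vanishes on $\tilde C_k$;
\item $\cU_{k+1}|_{S_k}\subseteq\cU_k$ and $J_{k+1}\subseteq J_k$; and
\item for each $\xi\in\cU_{k+1}$, the set
$\{\langle\xi,b_{S_{k+1}}(g)\rangle:g\in W_k\}$ is at positive distance from
$J_{k+1}$.
\end{enumerate}
The step from $k$ to $k+1$ may fail with probability
$2^{-k}\varepsilon/|S|$. To start, choose $\xi_1\in H_S$ vanishing on $C$ with
$\xi_1(e_s)=1$, and take $\rho_1=1/4$ and $J_1=[1/4,1/2]$.

Suppose that stage $k$ is complete. Take sets
$S^j\uparrow\Gamma\setminus\{1\}$ containing $S_k$. Let $\varphi^j$ and $V^j$ be
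given by Proposition~\ref{prop:countable} for $S^j$ and $1/j$, and let $f^j$ be
a new independent Gaussian field with covariance $\varphi^j$. Since
$\varphi^j\to1$ pointwise, the sets $A_j=\{f^j>1\}$ are almost invariant.
Define $Z$ and $Z^j$ as in Lemma~\ref{lem:local}, using $S_k$, $C_k$ and $A_j$,
and let $L_j$ be the closure of
\[
 \{\xi|_{S_k}:\xi\in H_{S^j}\ominus V^j,\ \xi|_{S_k}\in Z^j\}.
\]
By Lemma~\ref{lem:stable}, (D4) and (D3), the codimension of $L_j$ in $Z^j$ is
at most $1/j$. So Lemma~\ref{lem:local} applies.

Let $\tilde Z$ and $\tilde L_j$ be the same spaces formed from the raised
versions of $f_1,\ldots,f_{k-1},f^j$. Raising these fields has the same effect
on their law as conditioning on an event contained in $\{1\in A_j\}$, whose
probability is positive and does not depend on $j$. Hence
$(P_{\tilde Z}-P_{\tilde L_j})\delta_e\to0$ in probability for each
$e\in\cE_{S_k}$. The random vector $\xi_k$ belongs to $\tilde Z$ and does not
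depend on $j$. Approximating it by finitely supported vectors, we get
$\dist(\xi_k,\tilde L_j)\to0$ in probability.

Choose $j$ so large that, for every $s\in S$, this distance is less than
$\rho_k/2$ outside an event of probability $2^{-k}\varepsilon/|S|$. Require also
that $S^j$ contain the first $k$ elements of a fixed enumeration of
$\Gamma\setminus\{1\}$. Put $S_{k+1}=S^j$, $\varphi_k=\varphi^j$ and $f_k=f^j$.
Off the exceptional event, choose $\xi_{k+1}\in H_{S_{k+1}}\ominus V^j$ that
vanishes on $\tilde C_{k+1}$ and satisfies
$\|\xi_{k+1}|_{S_k}-\xi_k\|<\rho_k/2$. By
Proposition~\ref{prop:countable}(ii), some nondegenerate compact interval
$J_{k+1}\subseteq J_k$ is at positive distance from the values
$\langle\xi_{k+1},b_{S_{k+1}}(g)\rangle$, $g\in W_k$. By
Proposition~\ref{prop:countable}(i), conditions (b) and (c) hold once
$\rho_{k+1}<\rho_k/2$ is small enough. This completes the induction.

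Suppose that no step fails. By (b), the vectors $\xi_k$ converge in each
$\ell^2(\cE_{S_i})$ to a function $\xi$ on $\cE$ with $\xi|_{S_i}\in\cU_i$ for
all $i$. Thus $\xi=dh$ for some $h$ with $h(1)=0$ and $h(s)\geq3/4$, and $\xi$
vanishes on every $\tilde C_k$. Choose $t\in\bigcap_kJ_k$ and put $A=\{h>t\}$.
Then $e_s\in\partial A$ and $\partial A\cap C=\varnothing$.

Finally, let $e\in\partial A$ have level $k$. Since $\xi(e)\neq0$, we have
$\tilde f_k(o(e))>1$, and so $o(e)\in W_k$ by \eqref{eq:bump}. By (c),
\[
 |\xi(e)|\geq\dist(t,h(W_k))>0 .
\]
As $\xi$ is square-summable on $\cE_{S_k}$, there are only finitely many such
edges. Hence $A$ is thin.
\end{proof}

\subsection{A tree from thin sets}

\begin{proposition}\label{prop:tree}
Let $\ell\geq1$ be a level function, and let $C_0,T_0\subseteq\cE_S$ be
disjoint invariant random sets. Suppose that for every $e\in T_0$ there is a
thin set $A$ with $\partial A\cap(C_0\cup T_0)=\{e\}$. Then for each
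$\varepsilon>0$ there are an invariant random set $T\subseteq T_0$ with
$\den T\geq\den T_0-\varepsilon$ and an invariant random equivalence relation
$F\supseteq C_0$ such that contracting the $F$-classes turns $(\Gamma,T)$ into
a tree.
\end{proposition}

\begin{proof}
Move the edges of $C_0\cup T_0$ to level $0$; the given sets remain thin. For
a thin set $A$, let $n_k(A)$ be the number of edges of level $k$ in
$\partial A$. Order the sequences $n(A)=(n_0(A),n_1(A),\ldots)$
lexicographically.

Fix $e\in T_0$, and consider the thin sets containing $o(e)$ but not the other
endpoint of $e$. Recursively, let $m_k(e)$ be the least value of $n_k$ among
those with $n_i=m_i(e)$ for all $i<k$. Then $m_0(e)=1$. Each $n_k$ is lower
semicontinuous on the compact space $2^\Gamma$. So the sets in question with
$n_k\leq m_k(e)$ for all $k$ form a nonempty compact family, and they are
exactly the minimizers of $n$. The coordinatewise inequality
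\[
 n(A\cap B)+n(A\cup B)\leq n(A)+n(B)
\]
shows that this family is closed under finite intersections. By compactness it
has a smallest member $A_e$. The assignment $e\mapsto A_e$ is equivariant, and
it is measurable because analytic sets are measurable. We call $A_e$ and its
complement the \emph{sides} of $e$. The only edge of $C_0\cup T_0$ joining the
two sides is $e$.

\begin{claim}\label{clm:nested}
Let $e,e'\in T_0$ be distinct. Let $A$ be the side of $e$ that avoids the
endpoints of $e'$, and $B$ the side of $e'$ that avoids the endpoints of $e$.
Then $A\cap B=\varnothing$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $n'$ count, level by level, the edges between $A\cap B$ and
$\Gamma\setminus(A\cup B)$. Then
\[
 n(A\setminus B)+n(B\setminus A)+2n'=n(A)+n(B).
\]
The thin sets $A\setminus B$ and $B\setminus A$ separate the endpoints of $e$
and of $e'$, respectively. Minimality therefore forces $n'=0$. Any two
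elements of $\Gamma$ are joined by an edge of $\cE$, and
$\Gamma\setminus(A\cup B)$ contains an endpoint of $e$. So $A\cap B$ is empty.
\end{proof}

Choose constants $M_k$ such that
\[
 T=\{e\in T_0:m_k(e)\leq M_k\text{ for all }k\}
\]
has density at least $\den T_0-\varepsilon$. By the mass transport principle,
\[
 \sum_{s\neq1}\EE\Bigl[1_{\{\ell(e_s)=k\}}\,
 \#\{e\in T:e_s\in\partial A_e\}\Bigr]\leq M_k\den T<\infty
\]
for every $k$. Hence, almost surely, any two points of $\Gamma$ are separated
by only finitely many of the sets $A_e$, $e\in T$. Declare two points
$F$-equivalent if none of these sets separates them. Then $C_0\subseteq F$.
Each $e\in T$ is a bridge of the contracted graph, so that graph is acyclic.

We show that the classes of $x$ and $y$ are connected, by induction on the
number of sets $A_e$ separating $x$ from $y$. If this number is positive,
choose such an $e$ whose side $A$ containing $x$ is minimal under inclusion.
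Let $z\in A$ and $z'\notin A$ be the endpoints of $e$. Suppose that some
$e'\in T$ has a side $B$ containing $x$ but not $z$. Then $e'\neq e$, and $B$
avoids both endpoints of $e$. By Claim~\ref{clm:nested}, $B$ is disjoint from
one side of $e$. Since $x\in A\cap B$, we get $B\subsetneq A$. Thus $B$ also
separates $x$ from $y$, contradicting minimality. It follows that
$x\mathrel Fz$. The points $z'$ and $y$ are separated by one set fewer than $x$
and $y$, and the induction is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

By Lemma~\ref{lem:stable}, choose $S$ with $\dim H_S>1+c$. The group
$\langle S\rangle$ is infinite, since otherwise $\dim Z_S<1$. Let $C_0$ be the
wired uniform spanning forest of $\cE_S$, sampled independently on the cosets
of $\langle S\rangle$, with its edges oriented at random. Its components are
infinite and its expected degree is two \cite[Chapter~10]{LyonsPeres}, so
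$\den C_0=1$. Let $B$ be given by Lemma~\ref{lem:basis}. Since $\den B>c$, we
can choose $t<1$ and $\varepsilon>0$ with
\[
 t\Bigl(\den B-\frac{\varepsilon}{1-t}\Bigr)>c.
\]

Apply Proposition~\ref{prop:thin} to $C=C_0\cup B_t$, taking $\ell$ independent
of everything constructed so far. Let $B^*$ be the set of $e\in B$ for which
some thin set $A$ satisfies
\[
 \partial A\cap(C_0\cup B_t\cup\{e\})=\{e\}.
\]
By Lemma~\ref{lem:basis}, every $e\in B\setminus B_t$ has $v_e\notin\Span C$.
Hence $B\setminus(B^*\cup B_t)$ has density at most $\varepsilon$. Whether $e$
belongs to $B^*$ does not depend on the uniform variable that decides whether
$e\in B_t$. Therefore $\den(B\setminus B^*)\leq\varepsilon/(1-t)$, and
$T_0=B^*\cap B_t$ has density $t\den B^*>c$.

Proposition~\ref{prop:tree} now gives $T$ and $F$ with $\den T>c$. All
$F$-classes are infinite, because $C_0\subseteq F$. Make the underlying action
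free by taking its product with a Bernoulli shift, and pass to an ergodic
component $X$ on which still $\den T>c$. The orbit relation on $X$ is
$F*E_T$.

It remains to make the first factor ergodic. Pass to the product of $X$ with
the Bernoulli shift on $[0,1]^{\cE}$, which is again free and ergodic. Use the
new coordinates to put each edge of $T$ independently in $T''$ with
probability $c/\den T<1$, and in $T'$ otherwise. The orbit relation of the
product is
\[
 E=(F*E_{T'})*E_{T''},
\]
and $E_{T''}$ is treeable of cost $c$. Since $F$ is aperiodic and the Bernoulli
shift is mixing, every $F$-invariant subset of the product is the preimage of
a subset of $X$. If it is also $E_{T'}$-invariant, then it is $E_T$-invariant,
because each edge of $T$ has positive conditional probability of lying in
$T'$. It is then $E$-invariant, hence null or conull. Thus $F*E_{T'}$ is
ergodic, which proves the theorem. \qed

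\section{Consequences of the splitting}

In this section $\beta_1(\Gamma)>0$, and $E=F*E_T$ is an orbit relation on $X$
given by Theorem~\ref{thm:split}. So $F$ is ergodic and $T$ is a treeing of
finite positive cost.

\begin{proof}[Proof of Corollary~\ref{cor:mfi}]
If a free product decomposition of an ergodic relation is inessential in the
sense of \cite{AG}, then one factor agrees with the whole relation on a set of
positive measure. The factor $F$ does not, since it is ergodic and different
from $E$. Neither does $E_T$, since it meets the aperiodic relation $F$
trivially. So $\Gamma$ is not measurably freely indecomposable. The other
implication is \cite[Theorem~1.2]{AG}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:applications}(i)]
We use the tree cocycle of Monod and Shalom \cite{MS04}. Let
$\cH=\ell^2(\cE\times\cE)$, a multiple of the regular representation, and
write $\bar e$ for the reverse of $e$. For $x,y\in\Gamma$, let
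$e_1,\ldots,e_n$ be the oriented edges of the geodesic from $[x]_F$ to $[y]_F$
in the random tree, and put
\[
 q(x,y)=\sum_{j<n}
 \bigl(\delta_{(e_j,e_{j+1})}-\delta_{(\bar e_{j+1},\bar e_j)}\bigr).
\]
The coboundary $q(x,y)+q(y,w)+q(w,x)$ has norm at most $6$, so it defines a
class in $H^2_b(\Gamma,L^\infty(X,\cH))$. We show that this class is nonzero.

Otherwise there is an invariant random map $z\colon\Gamma^2\to\cH$ with
$z(x,y)+z(y,w)=z(x,w)$, at uniformly bounded distance from $q$. Since $q$
vanishes on $F$, the set $\{z(x,y):y\mathrel Fx\}$ is uniformly bounded. Let
$a(x)$ be its circumcenter, and replace $z(x,y)$ by $z(x,y)-a(x)+a(y)$. Now $z$
vanishes on $F$, and $\|z-q\|\leq M$ for some constant $M$. In particular,
$z(x,y)=\sum_iz(e_i)$ and $\|z(e_i)\|\leq M$.

The oriented edges of the Borel treeing $T$ form a finite measure space. On
it, having $F$-equivalent origins is an aperiodic measure-preserving relation.
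Let $\sigma$ be an aperiodic element of its full group. Choose $e_1$ according
to the normalized measure, choose $k_1,\ldots,k_{n-1}$ independently and
uniformly in $\{1,\ldots,D\}$, and put $e_{j+1}=\sigma^{k_j}(\bar e_j)$. This
gives a random geodesic, and each $e_i$ is independent of $(k_j)_j$. If $e_i$
and all the exponents other than $k_j$ are fixed, the $D$ values of $k_j$ give
distinct pairs $(e_j,e_{j+1})$. By the Cauchy--Schwarz inequality,
\[
 \EE\,|\langle z(e_i),\delta_{(e_j,e_{j+1})}\rangle|\leq M/\sqrt D .
\]
Pairing $q-z$ along this geodesic with $\sum_{j<n}\delta_{(e_j,e_{j+1})}$ gives
\[
 n-1\leq M\sqrt{n-1}+Mn^2/\sqrt D .
\]
This is false when $n$ is large and $D$ is much larger.

The inclusion $L^\infty(X,\cH)\to L^2(X,\cH)$ is injective on $H^2_b$. Indeed,
by \cite{BM,Kai}, both groups are spaces of alternating equivariant cocycles on
the cube of a doubly ergodic amenable $\Gamma$-space, with no nonzero
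coboundaries. Finally, $L^2(X,\cH)$ is a multiple of $\ell^2\Gamma$, so
$H^2_b(\Gamma,\ell^2\Gamma)\neq0$ by \cite[Corollary~3.4]{MS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:applications}(ii) and (iii)]
Tucker-Drob and Wr\'obel \cite[Theorem~1.3]{TDW} prove that, if $\Gamma$ has an
essential measurable splitting, then $A\wr\Gamma$ and $A'\wr\Gamma$ are orbit
equivalent whenever $A,A'$ are nontrivial and $A\times\Z$ is measure equivalent
to $A'\times\Z$. All infinite amenable groups are measure equivalent, so (ii)
follows.

An increasing exhaustion $E=\bigcup_nE_n$ is \emph{strongly increasing} if
each $E_n$ is freely independent from the orbit relation of some ergodic
element of $[E]$. Such an exhaustion implies rich ergodicity
\cite[Proposition~11.4]{Kechris}. Partition $T$ into graphs $T_0,T_1,\ldots$ of
positive cost, and let $E_n$ be generated by $F$ and the $T_i$ with $i<n$.
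Choose an ergodic $U\in[F]$. The graph of $U$ together with $T_n$ is a treeing.
Dai's construction \cite[proof of Theorem~4.1, stage $0$]{Dai}, applied to this
treeing, gives an ergodic $U'\in[E_U*E_{T_n}]$ with $E_{U'}$ freely independent
from $E_U$. The relations $E_n$ and $E_U*E_{T_n}$ are free with amalgamation
over $E_U$. Hence so are $E_n$ and $E_U*E_{U'}$, which means that $E_n$ and
$E_{U'}$ are freely independent. This proves (iii).
\end{proof}

\section{The cost of groups with the Haagerup property}

Recall that $\Gamma$ has the \emph{Haagerup property} if the constant function
$1$ is a pointwise limit of positive definite functions vanishing at infinity
\cite{CCJJV}.

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Let $S$ generate $\Gamma$, fix a linear order on $S$, and let $\varepsilon>0$.
Choose finitely many cycles in $\cE_S$ whose translates span a subspace of
codimension at most $\varepsilon$ in $Z_S^\perp$.

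Let $\varphi$ be a real positive definite function vanishing at infinity, with
$\varphi(1)=1$. After mixing it with a small multiple of $\delta_1$, we may
assume that $\varphi(g)<1$ for $g\neq1$. The associated Gaussian field $f$ is
then almost surely injective. Call the sets
$\{x:k\varepsilon\leq f(x)<(k+1)\varepsilon\}$, $k\in\Z$, the \emph{slabs} of
$f$. Let $N\subseteq\ell^2(\cE_S)$ be the orthogonal complement of those
translates of the chosen cycles whose vertices lie in a single slab. By taking
$\varphi$ close enough to $1$ on a large enough finite set, we ensure that
\[
 \dim N\leq\dim Z_S+2\varepsilon=1+\beta_1(\Gamma)+2\varepsilon .
\]

Order $\cE_S$ by the value of $f$ at the origin, breaking ties by the label.
Let $T(f)$ be the free minimal spanning forest for this order: it consists of
the edges whose endpoints are not joined by a path of lower edges. Let $T^*(f)$
consist of the edges $e$ for which some $\zeta\in N$ has $\zeta(e)\neq0$ and
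vanishes on all lower edges. For $e\in T^*(f)$, project $\delta_e$ onto the
subspace of $N$ vanishing below $e$. These projections are nonzero and pairwise
orthogonal, so (D5) gives
\begin{equation}\label{eq:star}
 \den T^*(f)\leq1+\beta_1(\Gamma)+2\varepsilon .
\end{equation}

\begin{claim}\label{clm:shift}
Let $f'=f+2\varepsilon\varphi$ and $s\in S$. If $e_s\in T(f')$, then
$e_s\in T^*(f)$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $G$ be the set of edges lower than $e_s$ for $f'$. Since $\varphi\leq1$, it
contains every edge lower than $e_s$ for $f$. Let $\Lambda$ be the slab of $f$
containing $1$. If $x\in\Lambda$ and $\varphi(x)\leq1/2$, then
\[
 f'(x)<f(1)+\varepsilon+\varepsilon=f'(1).
\]
So $G$ also contains all but finitely many edges with origin in $\Lambda$.

Let $A$ be the $G$-component of $1$; by hypothesis $s\notin A$. Define
$\zeta=d1_A$ on the edges of $\cE_S$ with origin in $\Lambda$, and $\zeta=0$
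elsewhere. Then $\zeta(e_s)\neq0$, and $\zeta$ vanishes on $G$. In particular,
it has finite support and vanishes below $e_s$. It is orthogonal to every cycle
contained in a single slab, so $\zeta\in N$.
\end{proof}

By \eqref{eq:gauss}, the total variation distance between the laws of $f$ and
$f'$ equals that between two Gaussians of variance one whose means differ by
$2\varepsilon$. This is less than $\varepsilon$. Claim~\ref{clm:shift} and
\eqref{eq:star} therefore give
\[
 \den T(f)\leq1+\beta_1(\Gamma)+(2+|S|)\varepsilon .
\]

To obtain a connected graph, let $f_n$ be $f$ rounded to the nearest point of
$[-n,n]\cap\frac1n\Z$. Let $T_n$ consist of the edges whose endpoints are not
joined by a path of edges that are strictly lower for $f_n$, where labels again
break ties. Edges now have only finitely many possible ranks, and induction on
the rank shows that $T_n$ connects $\Gamma$. An edge outside $T(f)$ lies outside
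$T_n$ for all large $n$, so $\limsup_n\den T_n\leq\den T(f)$.

Take the product of a Bernoulli shift with these Gaussian actions for
$\varepsilon=1,\frac12,\frac13,\ldots$. It is free, and it is mixing because
each covariance vanishes at infinity. Its cost is at most $1+\beta_1(\Gamma)$,
and Gaboriau's inequality \cite[Corollaire~3.23]{Gab02} gives equality.
\end{proof}

For Theorem~\ref{thm:split}, Proposition~\ref{prop:countable} took the place of
the Haagerup property. We have not found a similar replacement for
Theorem~\ref{thm:cost}, because we know no analogue of
Lemma~\ref{lem:closure} for cost. The first question below isolates a simple
form of this difficulty. The second concerns the endpoint in
Theorem~\ref{thm:split}.

\begin{question}
Suppose that an invariant random graph of density $d$ connects $1$ to each
element of a generating set of $\Gamma$ with probability at least $1/2$. Is the
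cost of $\Gamma$ bounded by a function of $d$?
\end{question}

\begin{question}
If $0<\beta_1(\Gamma)<\infty$, can one take $c=\beta_1(\Gamma)$ in
Theorem~\ref{thm:split}?
\end{question}

\end{document}
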